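# An amenable group with trivial positive theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-generator elementary amenable group that satisfies no positive sentence except those true in every group. The proof combines the finite-test method of Kharlampovich and Sklinos with a new transfer theorem: a finite system of equations with no solution in a free group has no solution in some elementary amenable quotient.

## 1. Introduction

A sentence in the language of groups is *positive* if it is built from equations using ∧, ∨, ∀ and ∃. A group has *trivial positive theory* if every positive sentence that it satisfies holds in all groups. This is a strong form of freeness: it excludes laws, bounded commutator width, and having finitely many conjugacy classes. We settle the following analogue of the von Neumann–Day problem.

> **Problem.** Must a group with trivial positive theory be non-amenable?

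### Previous results

Trivial positive theory was established for:

- nonabelian free groups, by Merzlyakov [M];
- many groups acting on trees, by Casals-Ruiz, Garreta and de la Nuez González [CGN];
- all acylindrically hyperbolic groups, by André and Fruchter [AF];
- certain torsion-free Tarski monsters, by Coulon, Fournier-Facio and Ho [CFH].

The first three classes contain nonabelian free subgroups. The last examples do not, but they are small cancellation limits of hyperbolic groups, and none is known to be amenable.

Results on the amenable side point in the opposite direction. Soluble groups satisfy laws. All locally finite groups satisfy a common nontrivial positive sentence, by the bound of Nikolov and Segal on commutator width [NS]. Nontriviality of the positive theory is preserved by extensions [CGN]. Finally, Coulbois and Khelif [CK] found equations over a free group that have a solution in every finite quotient but none in the free group.

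To my knowledge the Problem was open and the results below are new. I have not been able to search the literature, and the references are from memory.

### New results

**Theorem A.** *There is a two-generator torsion-free elementary amenable group with trivial positive theory.*

The *length* of a system of equations over a free group $F(X)$ is the total number of occurrences of unknowns and of powers $x^k$, where $x\in X$ and $k\in\mathbb Z$. Each such power counts once, whatever its exponent.

**Theorem B.** *For every $m$, the free group $F(X)$ has a torsion-free elementary amenable quotient $Q_m$ such that every system of equations over $F(X)$ of length at most $m$ that has a solution in $Q_m$ has a solution in $F(X)$.*

The solution in $F(X)$ need not lift the given one.

**Corollary C.**

1. *In the group of Theorem A, every word $w$ with $1\ne w(F_2)\ne F_2$ has infinite width. In particular, a finitely generated amenable group can have infinite commutator width.*
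2. *Every group is approximable by elementary amenable groups with bi-invariant metrics.*

Part 2 is made precise in Section 7. Its analogue for finite soluble groups is false [NST].

### Method and credit

Kharlampovich and Sklinos [KS] replace a statement $\forall x\exists y$ by its instances at finitely many small cancellation test words. They transfer the resulting existential sentence to a free group and extract a formal solution there. The essential point is uniformity: the words are chosen before the elements at which they are evaluated.

We follow this scheme in Section 6. Their transfer step uses universal equivalence with a free group, which no amenable group satisfies. Sections 2–5 provide a substitute for systems of bounded complexity. Uniformity of the test words is what keeps the complexity bounded.

Our cutting argument is modelled on Dunwoody's tracks, and our complexity refines an idea of Delzant and Potyagailo [DP]. The use of maps to $\mathbb Z$ goes back to Magnus and Howie. The final group has the same general form as the amenable lacunary hyperbolic groups of [OOS].

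Besides Bass–Serre theory and the fact that free groups are residually $p$, we use two published results.

**Fact 1** (quantifier reduction [CGN]). *If a group satisfies a positive sentence that fails in some group, then it satisfies a positive $\forall\exists$-sentence that fails in some group.*

**Fact 2** (Rhemtulla [R]). *If $1\ne w(F_2)\ne F_2$, then $w$ has infinite width in $F_2$.*

Neither is needed for Theorem B.

## 2. Equivariant systems

An *$H$-group* is a group $G$ on which $H$ acts by automorphisms. A *marking* of $G$ consists of an $H$-set of *types* and subgroups $V_\alpha\le G$ with $h(V_\alpha)=V_{h\alpha}$. A free product or amalgam of two groups is marked by its two factors unless stated otherwise.

### 2.1. Systems

An *$H$-system* $\Sigma$ over $G$ has a set of variables and a set of relations. Both are free $H$-sets with finitely many orbits. A *letter* is a variable or its formal inverse. Every letter $y$ has a type $\tau(y)$, and we say that $y$ goes from $\tau(y)$ to $\tau(y^{-1})$.

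Each relation has the form
$$y_1c_1\cdots y_kc_k=1,$$
with $k=2$ (a *digon*) or $k=3$ (a *triangle*). Indices are read modulo $k$. We require the following.

- The $j$-th *corner* has a type $\alpha_j$ and a constant $c_j\in V_{\alpha_j}$.
- The *side* $y_j$ is a letter going from $\alpha_{j-1}$ to $\alpha_j$. In a triangle it may instead be a *blank* $\square$, whose value is always $1$, with no restriction on the adjacent types.
- All these data are $H$-equivariant.

A *solution* in an equivariant quotient of $G$ is an equivariant assignment of values to the variables that satisfies the relations. We call $\Sigma$ *solvable* there if a solution exists.

Join each relation to the variables occurring in it. This defines the *components* of $\Sigma$. Each component is a system for its stabilizer, and $\Sigma$ is solvable if and only if its components are. If $\Sigma$ is connected, then $H$ is finitely generated, because it acts freely and cocompactly on a connected graph.

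### 2.2. Complexity

The *shape* of $\Sigma$ is the finite object obtained by passing to $H$-orbits and forgetting types and constants. Call the letters $y_j^{-1}$ and $y_{j+1}$ *linked* whenever $y_j,y_{j+1}$ are consecutive non-blank sides of a relation.

A *cocycle* on a shape is a function $z$ from letters to $\mathbb Q$ such that $z(y^{-1})=-z(y)$ and $\sum_jz(y_j)=0$ for every relation without blanks. A *coboundary* is a cocycle of the form
$$\delta\phi(y)=\phi(y^{-1})-\phi(y),$$
where $\phi$ takes equal values on linked letters.

The *complexity* of a connected shape is $(T,\nu,b)$, where:

- $T$ is the number of triangles;
- $\nu$ is the total number of non-blank sides of triangles;
- $b$ is the dimension of the space of cocycles modulo coboundaries.

Clearly $\nu\le3T$. A digon forces a cocycle to agree up to sign on its two sides. Every variable is joined by a chain of digons to a side of a triangle or, if $T=0$, to one chosen variable. Hence $b\le3T+1$.

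Order the triples satisfying these bounds lexicographically. This order is isomorphic to $\{0,1,2,\dots\}$, and we identify the two. Let $\kappa(\Sigma)$ be the largest complexity of a component of the shape of $\Sigma$, with $\kappa(\emptyset)=-1$. Thus **a bound on the number of orbits of triangles gives a bound on $\kappa$.**

We may *coarsen* a marking by mapping its types equivariantly to types with larger subgroups. This changes neither solutions nor complexity.

### 2.3. Freezing

Let $f:G\to\bar G$ be an equivariant quotient map that is injective on $\bigcup V_\alpha$. Then $f$ is injective on each product $V_\alpha V_{\alpha'}$.

Fix a solution in $\bar G$. Call a side from $\alpha$ to $\alpha'$ *short* if its value lies in $f(V_\alpha V_{\alpha'})$. Blanks are short, and one side of a digon is short if and only if the other is.

Assign to every short variable its unique lift in $V_\alpha V_{\alpha'}$. By uniqueness, digons with short sides then hold in $G$. Delete these variables and digons. In each triangle, replace a short letter with lift $vv'$ by $v\,\square\,v'$, and absorb $v,v'$ into the adjacent constants. Make these choices equivariantly.

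We call this *freezing*. The resulting system has the same set of triangles and is solvable in $\bar G$. Each of its solutions in $G$ extends to a solution of the original system.

Freezing also produces a system if we initially allow blanks in digons, or infinitely many orbits of short variables and of digons with short sides.

### 2.4. Rewriting

Suppose that $G=G'\rtimes C$, with both factors $H$-invariant, and let $\rho:G\to C$ be the retraction. Given a solution $y\mapsto\rho(y)$ of $\Sigma$ in $C$, we apply Reidemeister–Schreier rewriting.

For $c\in C$, introduce a variable $(c,y)$ standing for $c\,y\,(c\rho(y))^{-1}$. Put $(c,y^{-1})=(c\rho(y)^{-1},y)^{-1}$. Given a relation $g_1\cdots g_l=1$, listing both sides and constants, and a starting *position* $u_0\in C$, put $u_j=u_{j-1}\rho(g_j)$ and replace $g_j$ by $u_{j-1}g_ju_j^{-1}$.

This gives a $(C\rtimes H)$-system $\widetilde\Sigma$ over $G'$ with the same shape. Its types will be specified in each application.

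If $K\le G'$ is normal in $G$ and $H$-invariant, then solutions of $\widetilde\Sigma$ in $G'/K$ correspond to solutions of $\Sigma$ in $G/K$ that project to $y\mapsto\rho(y)$. The correspondence is $y=(1,y)\rho(y)$.

## 3. The cutting lemma

Let $\chi:H\to\mathbb Z$ be onto, with kernel $H_0$. Consider $H$-groups
$$G=\cdots *_{E_{-1}}G_0*_{E_0}G_1*_{E_1}\cdots,\qquad
\bar G=\cdots *_{E_{-1}}\bar G_0*_{E_0}\bar G_1*_{E_1}\cdots,$$
where $h$ shifts the indices of vertex and edge groups by $\chi(h)$. Let $f:G\to\bar G$ be an equivariant homomorphism that maps $G_n$ onto $\bar G_n$ and is the identity on each $E_n$.

Suppose that $G$ is marked and each type has a *level* $\lambda(\alpha)\in\mathbb Z\cup\{\infty\}$, with $\lambda(h\alpha)=\lambda(\alpha)+\chi(h)$. Assume that:

- $V_\alpha\le G_n$ if $\lambda(\alpha)=n$;
- $V_\alpha\le E_n$ for every $n$ if $\lambda(\alpha)=\infty$.

Mark $G_n$ by $E_{n-1}$, $E_n$ and the $V_\alpha$ of level $n$. Assume that $f$ is injective on the union of these subgroups.

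**Lemma 3.1.** *Let $\Sigma$ be an $H$-system over $G$ that is solvable in $\bar G$. There is an $H_0$-system $\Sigma'$ over $G_0$ such that:*

1. *$\Sigma'$ is solvable in $\bar G_0$, and if it is solvable in $G_0$, then $\Sigma$ is solvable in $G$;*
2. *$\Sigma'$ has no more orbits of triangles than $\Sigma$;*
3. *if $\Sigma$ is connected, then $\kappa(\Sigma')<\kappa(\Sigma)$.*

*Proof.* Fix a solution $y\mapsto\bar y$.

**Step 1: syllables.** Let $\ell$ be the line with vertex set $\mathbb Z$. For each type $\alpha$ of finite level, attach a pendant edge at $\lambda(\alpha)$ with free endpoint $o_\alpha$. Give this edge and endpoint the group $V_\alpha$. Call the resulting tree $\Theta$.

Both $G$ and $\bar G$ are fundamental groups of trees of groups over $\Theta$, with the same edge groups. The types of $G_n$ are the edges of $\Theta$ at $n$.

Let $S\supseteq\Theta$ be the Bass–Serre tree of $\bar G$, on which $\bar G\rtimes H$ acts. The translates of the $o_\alpha$ are leaves. Every other vertex has a level in $\mathbb Z$, preserved by $\bar G$. For $\lambda(\alpha)=\infty$, let $o_\alpha$ be the end $+\infty$ of $\ell$. In all cases $V_\alpha$ fixes $o_\alpha$.

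To a side $y$ from $\alpha$ to $\alpha'$ associate the geodesic
$$\gamma_y=[o_\alpha,\bar y\,o_{\alpha'}].$$
Call $y$ *degenerate* if the endpoints coincide. Then $\bar y$ lies in $V_\alpha$, or in $E_n$ for all large $n$. By the injectivity assumption it has a canonical lift to $G$.

A *frame* of an edge $\epsilon$ of $S$ is an element $g\in\bar G$ with $g^{-1}\epsilon\subseteq\Theta$. For nondegenerate $y$, choose a frame for each edge of $\gamma_y$. Use $1$ at the beginning and $\bar y$ at the end; at an infinite end, do so on a whole ray. For a blank, use $1$ throughout. Make the choices equivariantly, and for $y^{-1}$ use their translates by $\bar y^{-1}$.

At each interior vertex of $\gamma_y$, introduce a new letter, called a *syllable* of $y$. If the vertex has level $n$ and the incoming and outgoing frames are $g,g'$, the syllable has value $g^{-1}g'\in\bar G_n$. Its two types are the images of these edges in $\Theta$. The syllables of $y^{-1}$ are the inverses of those of $y$, and syllables of blanks are blanks.

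All but finitely many syllables of $y$ have value $1$, and their ordered product is $\bar y$. A syllable is short exactly when its two edges have a common frame.

**Step 2: relations.** For a relation of $\Sigma$, translate $\gamma_{y_j}$ by $\bar y_1c_1\cdots\bar y_{j-1}c_{j-1}$. The translated geodesics form a closed polygon whose corners are leaves or ends. Unless all sides are degenerate, their union is either a single geodesic or a tripod with a center. Each edge of the union is traversed twice, once in each direction.

The two translated frames of such an edge differ by an element of its edge group in $\Theta$. Using these elements as corner constants, we obtain a relation among the syllables at each interior vertex of the union. It is a triangle at the center of a tripod and a digon elsewhere. It holds in the relevant $\bar G_n$ by telescoping.

**Step 3: freezing and reassembling.** Freeze all these relations. Only finitely many orbits of variables and relations remain. Let $\Sigma'$ be the part of level $0$. The parts at other levels are its translates, so the shape of $\Sigma'$ is the quotient of the whole collection by $H$. Assertion 2 is clear.

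Suppose that $\Sigma'$ is solvable in $G_0$. Translating the solution and restoring the frozen values gives values in the groups $G_n$ to all syllables. Give each nondegenerate variable the product of its syllables, and each degenerate variable its canonical lift.

The relations of Step 2 now imply those of $\Sigma$. Indeed, the edge-group constants between neighbouring relations cancel. At an extremity of the polygon, the outermost constant is the original corner constant, or the product of the corner constants and degenerate side located there. At an infinite extremity, this is true sufficiently far out. These last identities take place in one edge group, so they also hold in $G$. The same applies to a relation whose sides are all degenerate. This proves assertion 1.

**Step 4: complexity.** Suppose that $\Sigma$ is connected, with complexity $(T,\nu,b)$. Let $\Delta$ be a component of the shape of $\Sigma'$, with complexity $(T',\nu',b')$.

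Each triangle produces at most one triangle, and blank sides remain blank. Hence $(T',\nu')\le(T,\nu)$. We may assume equality. Then:

> $(*)$ Every triangle of $\Sigma$ has a center, and each of its non-blank sides has a non-short syllable there.

No variable is degenerate. Indeed, degeneracy passes across digons, and by $(*)$ it cannot reach a triangle. By connectedness, one degenerate variable would force $\Sigma$ to consist of digons and degenerate variables. Then $\Sigma'$ would be empty.

Define an integer $d(y)$ for every letter. If $\tau(y)$ has finite level, put $d(y)=\lambda(\tau(y))$. Otherwise $\gamma_y$ begins by descending $\ell$ from $+\infty$, and $d(y)$ is the level at which it leaves $\ell$. It does leave, because its other endpoint is a leaf or an end along which the level tends to $+\infty$. We have
$$d(hy)=d(y)+\chi(h).\tag{3.1}$$

*Linked letters have the same value of $d$.* This is clear at a corner of finite level. At a corner of infinite level, the constant fixes $\ell$ pointwise. If the two values differed, the relation would be a triangle centered at the higher departure vertex. The other letter would continue along $\ell$ there, so its syllable would be short. This contradicts $(*)$.

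It follows that $z_0(y)=d(y^{-1})-d(y)$ defines a cocycle on the shape of $\Sigma$. It is not a coboundary. For if $z_0=\delta\phi$ with $\phi$ invariant under $H$, then $d-\phi$ agrees on linked letters and on mutually inverse letters. It is therefore constant, by connectedness. This contradicts (3.1).

Now let $z$ be a cocycle on $\Delta$. Regard it as an $H$-invariant function on syllables, equal to zero on short syllables and outside $\Delta$. Put
$$\hat z(y)=\sum_{\sigma\text{ a syllable of }y}z(\sigma).$$
This is a cocycle on the shape of $\Sigma$. In a relation without blanks, contributions paired by digons cancel, and the contributions at a center sum to zero by $(*)$.

We claim that if $\hat z+t z_0=\delta\phi$ for some $t\in\mathbb Q$, then $z$ is a coboundary. For a syllable $\sigma$ of the letter $y$, at level $n(\sigma)$, set
$$\psi(\sigma)=\phi(y)+\sum_{\sigma'\text{ before }\sigma\text{ in }y}z(\sigma')+t\bigl(n(\sigma)-d(y)\bigr).$$
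This function is $H$-invariant by (3.1). Substituting $\delta\phi=\hat z+tz_0$ gives
$$\psi(\sigma^{-1})-\psi(\sigma)=z(\sigma).\tag{3.2}$$

Consider two linked letters of $\Sigma$, read away from their common corner. They have equal values of $\phi$ and of $d$. Their corresponding syllables have equal values of $z$ until the two geodesics separate. Hence $\psi$ agrees on corresponding syllables, up to and including those at the center. For syllables paired by a digon, (3.2) shows that $\psi$ also agrees on their inverses. This covers all linked pairs in $\Delta$. So $z=\delta\psi$, proving the claim.

Choose cocycles $z_1,\dots,z_{b'}$ on $\Delta$ that are independent modulo coboundaries. By the claim, $z_0,\hat z_1,\dots,\hat z_{b'}$ are independent modulo coboundaries. Thus $b'<b$. ∎

## 4. Products of groups

### 4.1. Tameness

The following condition will supply the maps to $\mathbb Z$ required by Lemma 3.1.

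A group is *tame* if it is residually a finite $p$-group for every prime $p$. Tame groups are torsion-free. An $H$-group $P$ is *tame* if $P\rtimes H$ is tame. An $H$-set is *tame* if, for every prime $p$ and every finite subset, some equivariant map to a finite set on which $H$ acts through a $p$-group is injective on that subset.

These properties pass to subgroups of $H$ and to invariant subgroups or subsets. We also use the standard observation that a group is residually $p$ if it has a residually $p$ normal subgroup of finite $p$-power index.

**Lemma 4.1.**

1. *Direct and free products of two tame $H$-groups are tame $H$-groups.*
2. *Let $H$ be finitely generated, and let $Y$ be an orbit with more than one point in a tame $H$-set. There are an epimorphism $\chi:H\to\mathbb Z$ and a function $\lambda:Y\to\mathbb Z$ with $\lambda(hi)=\lambda(i)+\chi(h)$.*

*Proof.* (1) The group $(P\times Q)\rtimes H$ embeds in $(P\rtimes H)\times(Q\rtimes H)$. By normal forms, any nontrivial element of $(P*Q)\rtimes H$ survives in a quotient $(\bar P*\bar Q)\rtimes\bar H$ with $\bar P,\bar Q,\bar H$ finite $p$-groups. This quotient has a free normal subgroup of $p$-power index.

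(2) Fix $i\in Y$, with stabilizer $H_i$. For each $p$, the image of $H_i$ is proper in some finite $p$-quotient of $H$. Hence $H_i$ lies in a normal subgroup of index $p$. The finitely generated abelian group $H/H_i[H,H]$ is therefore infinite. Choose an epimorphism $\chi$ killing $H_i$, and put $\lambda(hi)=\chi(h)$. ∎

### 4.2. Binary products

A *product* is an operation $P\circ Q=(P*Q)/K(P,Q)$ on groups with the following properties.

- **(P1)** $K(P,Q)\le\ker(P*Q\to P\times Q)$, and any homomorphisms $P\to P'$, $Q\to Q'$ carry $K(P,Q)$ into $K(P',Q')$.
- **(P2)** If $P,Q$ are elementary amenable, so is $P\circ Q$.
- **(P3)** If $P,Q$ are tame $H$-groups, so is $P\circ Q$.

A product is *$r$-faithful* if, for every $H$ and all tame $H$-groups $P,Q$, each $H$-system over $P*Q$ of complexity less than $r$ that is solvable in $P\circ Q$ is solvable in $P*Q$. The direct product is a product, and it is vacuously $0$-faithful.

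A *split amalgam* is an amalgam $W=A*_CB$ together with retractions $A\to C$ and $B\to C$. If their kernels are $P,Q$, then $W=(P*Q)\rtimes C$. Put $K(W)=K(P,Q)$. By (P1), this subgroup is normal in $W$ and is respected by maps of split amalgams that commute with the retractions. The map $W\to W/K(W)$ is injective on $A\cup B$.

**Lemma 4.2.** *Suppose that $\circ$ is $r$-faithful. Let $H$ act on a split amalgam $W=A*_CB$, preserving its structure, with $A,B$ tame $H$-groups. Every $H$-system over $W$ of complexity less than $r$ that is solvable in $W/K(W)$ is solvable in $W$.*

*Proof.* Rewrite along $W\to C$ as in §2.4. Constants from $A$ and $B$ become constants from $P$ and $Q$, respectively. These are tame $(C\rtimes H)$-groups, and the shape is unchanged. ∎

### 4.3. Products of many copies

Let $P^{*I}$ be the free product of copies $P_i$ of $P$, for $i\in I$. It is functorial for homomorphisms of $P$ and for partial maps of $I$, where a factor outside the domain is killed. Actions of $H$ on $P$ and $I$ give an action on $P^{*I}$.

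**Proposition 4.3.** *Given a product $\circ$, there are quotients $N(P,I)=P^{*I}/R(P,I)$ with the following properties. We omit $P$ when it is fixed.*

1. *$N$ is functorial for homomorphisms of $P$ and partial maps of $I$. We have $R(I)=1$ for $|I|\le1$, and $R(I)$ is the union of the $R(J)$ over finite $J\subseteq I$. In particular, $N(J)$ is a retract of $N(I)$ whenever $J\subseteq I$.*
2. *If $I=A\cup B$ and $W(A,B)=N(A)*_{N(A\cap B)}N(B)$, then the kernel of $W(A,B)\to N(I)$ lies in $K(W(A,B))$.*
3. *If $P$ is elementary amenable, so is $N(I)$.*
4. *If $P$ is a tame $H$-group and $I$ is a tame $H$-set, then $N(I)$ and $P^{*I}$ are tame $H$-groups.*

*Proof.* We define $R(I)$ for finite $I$, and prove functoriality, by induction on $|I|$. For $|I|\ge2$, let $R(I)$ be the intersection of the kernels of the following maps from $P^{*I}$:

- (i) the maps to $N(J)$ induced by partial maps $I\to J$ with $|J|<|I|$;
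- (ii) the maps to $W(A,B)/K(W(A,B))$, where $I=A\cup B$ and both subsets are proper.

Up to isomorphism, there are finitely many such maps. The definition respects homomorphisms of $P$, bijections of index sets, and partial maps to smaller sets. It remains to show that $R(J)\le R(I)$ for $J\subsetneq I$.

The maps (i) kill $R(J)$ by induction. So does a map (ii) when $J\subseteq A$ or $J\subseteq B$. Otherwise $A\cap J$ and $B\cap J$ are proper subsets covering $J$. Then $R(J)$ maps into $K(W(A\cap J,B\cap J))$, which maps into $K(W(A,B))$.

For infinite $I$, define $R(I)$ as the directed union in assertion 1. This proves 1, and the argument of the preceding paragraph proves 2.

For finite $I$ with $|I|\ge2$, the group $N(I)$ embeds in the finite direct product of the targets of (i) and (ii). A target of (ii) has the form
$$(P'\circ Q')\rtimes N(A\cap B),$$
where $P'\rtimes N(A\cap B)=N(A)$ and $Q'\rtimes N(A\cap B)=N(B)$. Induction and (P2), followed by directed unions, prove 3.

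The same induction, using (P3) with acting group $N(A\cap B)\rtimes H$, proves 4 for $N(I)$ when $I$ is finite and $H$ acts trivially on it. For $P^{*I}$ in this case, use Lemma 4.1.

In general, fix a prime $p$ and a nontrivial element of $N(I)\rtimes H$. Map $I$ equivariantly to a finite set $I'$ on which $H$ acts through a $p$-group, injectively on the indices occurring in that element. By 1, the element survives in $N(I')\rtimes H$. If $H_1$ is the kernel of the action on $I'$, then $N(I')\rtimes H_1$ is residually $p$ and is normal of $p$-power index. This proves 4 for $N(I)$, and the argument for $P^{*I}$ is identical. ∎

## 5. The transfer theorem

Mark $P^{*I}$ by the subgroups $P_i$ and by one extra $H$-fixed type $\bullet$ with $V_\bullet=1$.

**Proposition 5.1.** *Let $\circ$ be $r$-faithful, and construct $N$ from $\circ$. Let $P$ be a tame $H$-group and $I$ a tame $H$-set. Suppose that an $H$-system $\Sigma$ over $P^{*I}$ is solvable in $N(P,I)$. Then it is solvable in $P^{*I}$ in each of the following cases:*

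- *(a) $\kappa(\Sigma)<r$.*
- *(b) $\Sigma$ is connected, $\kappa(\Sigma)=r$, and $H$ fixes no point of $I$.*
- *(c) $\Sigma$ is connected, $\kappa(\Sigma)=r$, and there is a blank whose two adjacent types are equal or include $\bullet$.*

*Proof.* We induct on $\kappa(\Sigma)$, for all $H,P,I$ simultaneously. Passing to components, assume that $\Sigma$ is connected. Then $H$ is finitely generated. Discarding orbits that are not needed for the types or the given solution, assume that $I$ has finitely many orbits.

For invariant $J\subseteq I$, put $M(J)=N(J)*P^{*(I\setminus J)}$. We pass from $M(I)=N(I)$ to $M(\emptyset)=P^{*I}$ one orbit at a time. So suppose that $J=Z\sqcup Y$, where $Y$ is an orbit, and that $\Sigma$ is solvable in $M(J)$. We must solve it in $M(Z)$.

For $S\subseteq Y$, put
$$U(S)=N(Z\cup S)*P^{*(I\setminus J)},\qquad \Psi=U(\emptyset).$$
Thus $M(J)=U(Y)$ and $M(Z)=\Psi*P^{*Y}$. Proposition 4.3(2) and (P1) give
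$$\ker\bigl(W\to U(S\cup S')\bigr)\le K(W),\quad\text{where }W=U(S)*_{U(S\cap S')}U(S'),\tag{5.1}$$
and
$$\ker\bigl(\Psi*N(S)\to U(S)\bigr)\le K(\Psi,N(S)).\tag{5.2}$$
In each case, the kernel is normally generated by the corresponding kernel without the free factor $P^{*(I\setminus J)}$. The groups $U(S)$ and $N(S)$ are tame for any subgroup of $H$ preserving $S$.

**Case 1: $Y=\{i\}$.** We are in (a) or (c). By (5.2), $\Sigma$ is solvable in $\Psi\circ P_i$. Coarsen the marking to the two factors of $M(Z)=\Psi*P_i$. The type $\bullet$ can be assigned to either factor.

In (a), apply $r$-faithfulness.

In (c), assign $\bullet$ so that the distinguished blank has the same type at both ends. Delete this blank throughout its orbit and multiply its two adjacent constants. This turns an orbit of triangles into digons. Freeze to remove any digons with blanks. The resulting system has fewer orbits of triangles than $\Sigma$, so its complexity is less than $r$. Again $r$-faithfulness applies.

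**Case 2: $|Y|>1$.** Take $\chi$ and $\lambda:Y\to\mathbb Z$ from Lemma 4.1, and let $H_0=\ker\chi$. Give all types outside $Y$, including $\bullet$, level $\infty$. Write $U[a,b]=U(\lambda^{-1}[a,b])$, so that an empty interval gives $\Psi$.

For $n\ge0$, let $L_n$ be the amalgam of the groups $U[k,k+n]$, $k\in\mathbb Z$, along the groups $U[k+1,k+n]$. By Proposition 4.3(1), $U(Y)$ is the direct limit of the surjections $L_0\to L_1\to\cdots$. The variables form a free $H$-set and there are finitely many orbits of relations. Hence $\Sigma$ is solvable in some $L_n$.

*Descent from $L_{n+1}$ to $L_n$.* Apply Lemma 3.1 with
$$G_k=U[k,k+n]*_{U[k+1,k+n]}U[k+1,k+n+1],$$
$$\bar G_k=U[k,k+n+1],\qquad E_k=U[k+1,k+n+1].$$
Every marked subgroup of $G_k$ lies in one of its two factors, and (5.1) gives the required injectivity. The resulting system has complexity less than $\kappa(\Sigma)\le r$. After coarsening, (5.1) and Lemma 4.2 solve it in $G_0$. Hence $\Sigma$ is solvable in $L_n$. Repeating this, we solve $\Sigma$ in $L_0$.

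*Descent from $L_0$ to $M(Z)$.* Put $Y_k=\lambda^{-1}(k)$, and apply Lemma 3.1 with
$$G_k=\Psi*P^{*Y_k},\qquad \bar G_k=U(Y_k),\qquad E_k=\Psi.$$
The retractions onto the marked subgroups give the required injectivity. We obtain an $H_0$-system $\Sigma'$ over $\Psi*P^{*Y_0}$, solvable in $U(Y_0)$, with $\kappa(\Sigma')<\kappa(\Sigma)$. By (5.2) and $r$-faithfulness, it is solvable in $\Psi*N(P,Y_0)$.

Add a fixed index $\star$ to $Y_0$. The group $\Psi*P^{*Y_0}$ is an equivariant retract of
$$(\Psi\times P)^{*(Y_0\sqcup\{\star\})},$$
with $\Psi$ placed in the factor indexed by $\star$. Regard $\Sigma'$ as a system over this larger group. By functoriality, it is solvable in $N(\Psi\times P,Y_0\sqcup\{\star\})$. Case (a) of the induction hypothesis solves it in the larger free product. Retracting solves it in $G_0$. Hence $\Sigma$ is solvable in $M(Z)$. ∎

**Theorem 5.2.** *For every $r\ge0$ there is an $r$-faithful product $\circ_r$.*

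*Proof.* Start with the direct product. Given $\circ_r$, construct $N$ from it. Write $P*Q=P^{*Q}\rtimes Q$, where $P_q=qPq^{-1}$, and define
$$P\circ_{r+1}Q=N(P,Q)\rtimes Q.$$
Here $Q$ acts on the index set $Q$ by left translation.

Properties (P1) and (P2) follow from Proposition 4.3. For the containment in (P1), use the map from the index set to a point.

Suppose that $P,Q$ are tame $H$-groups, and put $\widetilde H=Q\rtimes H$. Then $P$, acted on through $H$, is a tame $\widetilde H$-group, because $P\rtimes\widetilde H=(P\times Q)\rtimes H$. Also $Q$ is a tame $\widetilde H$-set, as one sees from its images in the finite $p$-quotients of $\widetilde H$. Proposition 4.3(4) gives (P3).

Now let $\Sigma$ be an $H$-system over $P*Q$, of complexity at most $r$, with a solution in $P\circ_{r+1}Q$. We may assume that its shape is connected. Rewrite along the retraction to $Q$, obtaining an $\widetilde H$-system $\widetilde\Sigma$ over $P^{*Q}$ that is solvable in $N(P,Q)$. Type $P$ at position $q$ becomes type $q$, and type $Q$ becomes $\bullet$.

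The components of $\widetilde\Sigma$ are permuted transitively by $\widetilde H$. Choose one, with stabilizer $H'$. Proposition 5.1 finishes the proof if $\kappa(\Sigma)<r$, or if $H'$ fixes no point of $Q$. It also does so if $\Sigma$ has a blank. Indeed, positions do not change across blanks or $P$-corners, so condition (c) then holds.

In the remaining case there are no blanks and $H'$ fixes a point of $Q$. There is then an $\widetilde H$-equivariant map from the set of components of $\widetilde\Sigma$ to $Q$. If the letter $y$ has type $Q$, let $g(y)$ be the image of the component containing $(1,y)$. If it has type $P$, put $g(y)=1$. The function $g$ is $H$-equivariant.

At a corner $y\,c\,y'$ of type $Q$, the letters $(1,y^{-1})$ and $(c,y')$ belong to the same component. Hence
$$g(y^{-1})=c\,g(y').\tag{5.3}$$
Let $p(y)\in P$ be the projection of the given solution, and assign
$$y\longmapsto g(y)\,p(y)\,g(y^{-1})^{-1}\in P*Q.$$
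By (5.3), all $Q$-corners cancel. Each relation evaluates to a conjugate of its value under the projected solution in $P$, which is $1$. So this assignment solves $\Sigma$. ∎

### Ordinary equations

Introducing new unknowns converts an ordinary system over a free group into equations of the forms $y_1y_2y_3=1$ and $y=x^k$. Their number is bounded in terms of the length of the system.

Give all letters one fixed type. The first kind of equation is a triangle with trivial constants. The second is the triangle
$$y\cdot1\cdot\square\cdot x^{-k}\cdot\square\cdot1=1,$$
whose middle corner has type $\langle x\rangle$. Thus systems of bounded length become systems, with $H=1$, having boundedly many triangles.

**Proof of Theorem B.** Choose $r$ greater than the complexities arising from systems of length at most $m$. Construct $N$ from $\circ_r$, and put $Q_m=N(\mathbb Z,X)$. By Proposition 4.3, this group is elementary amenable and tame, hence torsion-free. Apply Proposition 5.1(a) with $H=1$. ∎

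## 6. Proof of Theorem A

### 6.1. A uniform finite test

The next lemma plays the role of the finite-test lemma of [KS]. Its proof is a marker argument of Merzlyakov's kind.

**Lemma 6.1.** *Let $\mathcal S(z_1,\dots,z_k,\bar y)$ be a coefficient-free system of at most $m$ equations, each of length at most three. Put $D=3m+1$ and*
$$w_j=t\,v_{(j-1)D+1}\,t\,v_{(j-1)D+2}\cdots t\,v_{jD}\,t\qquad(1\le j\le k).$$
*Let $\Gamma=\langle W,t\mid tAt^{-1}=B\rangle$ be any HNN extension, and let $v_1,\dots,v_{kD}\in W$ lie in distinct double cosets $Av_eB$. If $\mathcal S(\bar w,\bar y)$ is solvable in $\Gamma$, then $\mathcal S(\bar z,\bar y)$ is solvable in the free group $F(z_1,\dots,z_k)$.*

*Proof.* Let $o$ be the base vertex of the Bass–Serre tree. A *turn* is an oriented geodesic of length two. The turns
$$\theta_e=(t^{-1}o,\ o,\ v_et\,o)$$
lie in distinct $\Gamma$-orbits, by the double coset assumption. The $t$-exponent increases along each, so none is equivalent to the reverse of any of them. The turns along $[o,w_jo]$ are translates of $\theta_{(j-1)D+1},\dots,\theta_{jD}$, each occurring once.

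Fix a solution in $\Gamma$. Each equation gives a possibly degenerate tripod, and at most three turns of its sides are located at its center. Since $D>3m$, for each $j$ we can choose an index $e(j)$ occurring in $w_j$ such that no translate of $\theta_{e(j)}$, or of its reverse, is one of these central turns.

For $g\in\Gamma$, read along $[o,go]$. Write $z_j$ at each translate of $\theta_{e(j)}$, and $z_j^{-1}$ at each translate of its reverse. Call the resulting word $s(g)$. Then
$$s(1)=1,\qquad s(g^{-1})=s(g)^{-1},\qquad s(w_j)=z_j.$$
In each equation, the letters written along the legs of the tripod cancel, and none is written at the center. Thus $s$ sends the given solution to a solution in $F(z_1,\dots,z_k)$. ∎

### 6.2. The group

We define groups $U[0,n]$ generated by $x_0,\dots,x_n$. Write $U[k,k+n]$ for the copy with indices shifted by $k$. An empty interval gives the trivial group, and $U[0,0]=\langle x_0\rangle\cong\mathbb Z$.

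Let $K_n$ denote the kernel defining $\circ_n$. For $n\ge0$, put
$$W_n=U[0,n]*_{U[1,n]}U[1,n+1],\qquad U[0,n+1]=W_n/K_n(W_n).$$
Inductively, $W_n$ is a split amalgam whose retractions kill $x_0$ and $x_{n+1}$. By (P1), both factors embed in $U[0,n+1]$ and are retracts of it, obtained by killing the missing generator. So the construction continues.

By (P2) and (P3), every $U[0,n]$ is elementary amenable and tame. Define
$$U=\bigcup_nU[-n,n],\qquad \mathbf G=U\rtimes\langle t\rangle,\qquad tx_it^{-1}=x_{i+1}.$$
Then $\mathbf G$ is torsion-free, elementary amenable, and generated by $x=x_0$ and $t$.

Let $L_n$ be the amalgam of the groups $U[k,k+n]$ along the groups $U[k+1,k+n]$. Then $U=\varinjlim L_n$. Put
$$\Gamma_n=L_n\rtimes\langle t\rangle=\langle W_n,t\mid t\,U[0,n]\,t^{-1}=U[1,n+1]\rangle.$$

**Lemma 6.2.** *For every $l$ there is an $n$ such that each system over $F(x,t)$ of length at most $l$ that is solvable in $\mathbf G$ is solvable in $\Gamma_n$.*

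*Proof.* Encode the system over $\langle x\rangle*\langle t\rangle$. Rewrite along the retraction to $\langle t\rangle$, using the projection of the given solution, as in Theorem 5.2. We obtain a $\mathbb Z$-system, solvable in $U$, with at most $T$ orbits of triangles, where $T$ depends only on $l$. Choose $n$ greater than every complexity with at most $T$ triangles.

The rewritten system is solvable in $L_j$ for some $j\ge n$. Give type $i$ level $i$, and give $\bullet$ level $\infty$.

For any $q\ge n$, Lemma 3.1 applies to $L_q\to L_{q+1}$, with vertex maps the translates of $W_q\to W_q/K_q(W_q)$. The system it produces has at most $T$ triangles, hence complexity less than $q$. Lemma 4.2 solves it in $W_q$. Thus solvability descends from $L_{q+1}$ to $L_q$, and eventually to $L_n$. Undoing the rewriting proves the lemma. ∎

### 6.3. Conclusion

By Fact 1, it suffices to show that any positive sentence
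$$\varphi=\forall z_1\cdots\forall z_k\,\exists\bar y\ \bigvee_i\mathcal S_i(\bar z,\bar y)$$
true in $\mathbf G$ is true in all groups. After adding existential variables, assume that each $\mathcal S_i$ has at most $m$ equations, each of length at most three.

Take the words of Lemma 6.1. For each $n$, evaluate them at
$$v_e=x_{n+1}x_0^e=t^{n+1}xt^{-n-1}x^e,$$
and call the results $\bar w^{(n)}$. The lengths of the systems $\mathcal S_i(\bar w^{(n)},\bar y)$ have a bound $l$ **independent of $n$**. Choose $n$ for this $l$ by Lemma 6.2.

Since $\mathbf G\models\varphi$, some $\mathcal S_i(\bar w^{(n)},\bar y)$ is solvable in $\mathbf G$. It is therefore solvable in $\Gamma_n$.

Killing $x_1,\dots,x_n$ defines a map $W_n\to F(x_0,x_{n+1})$. It sends the associated subgroups of $\Gamma_n$ to $\langle x_0\rangle$ and $\langle x_{n+1}\rangle$. The double cosets
$$\langle x_0\rangle\,x_{n+1}x_0^e\,\langle x_{n+1}\rangle\qquad(e\ge1)$$
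are distinct. Hence Lemma 6.1 applies and solves $\mathcal S_i(\bar z,\bar y)$ in $F(\bar z)$. Evaluating this solution at any tuple in any group shows that $\varphi$ holds in all groups. ∎

## 7. Proof of Corollary C

**(1)** Fix $k$. The assertion that every product of $k+1$ values of $w^{\pm1}$ is a product of $k$ such values is a positive sentence. By Fact 2 it fails in $F_2$. Hence it fails in $\mathbf G$.

**(2)** The precise statement is as follows. Let $E$ be a finite subset of a group $\Lambda$, and let $\varepsilon>0$. Then there are an elementary amenable group $Q$, a bi-invariant metric $d\le1$ on $Q$, and a map $\phi:E\to Q$ such that
$$d(\phi(g)\phi(h),\phi(gh))\le\varepsilon\quad(g,h,gh\in E),\qquad d(\phi(g),\phi(h))=1\quad(g\ne h).$$

Let $F$ be free on $\{x_g:g\in E\}$. Put $\mathcal R=\{x_gx_hx_{gh}^{-1}:g,h,gh\in E\}$, and choose an integer $k\ge1/\varepsilon$.

For $g\ne h$, the element $x_gx_h^{-1}$ is not a product of at most $k$ conjugates of elements of $\mathcal R^{\pm1}$, as one sees by mapping $F$ to $\Lambda$. This says that finitely many equations have no solution in $F$. By Theorem B, none has a solution in some elementary amenable quotient $Q$.

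For $u\in Q$, let $|u|$ be the least number of conjugates of images of elements of $\mathcal R^{\pm1}$ with product $u$, or $\infty$ if there is no such expression. Set
$$d(u,v)=\min\{1,|uv^{-1}|/k\},$$
and let $\phi(g)$ be the image of $x_g$. These have the required properties. ∎
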